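# Lossless decomposition of vertex connectivity and nearly linearly many independent spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zehavi and Itai conjectured in 1989 that every $k$-connected graph has $k$ independent spanning trees at every root. For large $k$, the best known bound for general $n$-vertex graphs is $\Omega(k/\log^2 n)$. It comes from disjoint connected dominating sets, a method that cannot give more than $O(k/\log n)$. We prove the bound $\Omega(k/\log\log n)$ whenever $k\ge C\log^4 n$.

We also prove that, for every $t\le ck/\log n$, a $k$-connected graph can be partitioned into $t$ dominating subgraphs, each $\Omega(k/t)$-connected. This answers a question of Censor-Hillel, Ghaffari and Kuhn. It also gives the optimal bound $\Omega(k/\log n)$ for vertex-disjoint connected dominating sets.

## 1. Introduction

Throughout, $G=(V,E)$ has $n\ge2$ vertices, $N[S]$ is the closed neighbourhood of $S$, and $\log$ is the natural logarithm. The letters $c$ and $C$, with or without indices, denote positive absolute constants.

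A set $S$ is a *connected dominating set* (CDS) if $G[S]$ is connected and $N[S]=V$. Spanning trees rooted at $r$ are *independent* if, for every vertex $v$, their $v$–$r$ paths are pairwise internally vertex-disjoint.

### Previous results

**Decomposing connectivity.** Censor-Hillel, Ghaffari and Kuhn [1, 2] proposed CDS packings as the vertex analogue of the Tutte–Nash-Williams spanning tree packings. They showed that every $k$-connected graph has a *fractional* CDS packing of size $\Omega(k/\log n)$, and that this is optimal. For *disjoint* CDSs, the best known bound is $\Omega(k/\log^2 n)$, due to Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [3].

The first open problem of [1] asks whether the logarithmic loss can be avoided altogether. Can the graph be decomposed into subgraphs of logarithmic connectivity, preserving the total connectivity up to a constant factor? The authors observe that this would allow broadcast throughput $\Theta(k)$ with $O(\log n)$-bit messages, by network coding within each subgraph.

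**Independent spanning trees.** Zehavi and Itai [4] conjectured that every $k$-connected graph has $k$ independent spanning trees at every root. This is known for $k\le4$ [4–7], and exactly or asymptotically for random and pseudorandom graphs [8, 9].

For general graphs and large $k$, the best known bound is $\Omega(k/\log^2 n)$, obtained from the disjoint CDSs of [3]. As [8, 9] point out, the examples of [2] show that disjoint CDSs cannot give more than $O(k/\log n)$ trees.

### New results

**Theorem 1.** *If $G$ is $k$-connected and $k\ge C\log^4 n$, then for every root $r$ it has at least $ck/\log\log n$ independent spanning trees.*

Call $Y\subseteq V$ **$\kappa$-robust** if $Y\setminus F$ is a CDS whenever $|F|<\kappa$. In that case $G[Y]$ has no separating set of size less than $\kappa$, and $|N[v]\cap Y|\ge\kappa$ for every $v\in V$. The vertex set of a $k$-connected graph is $k$-robust.

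**Theorem 2.** *Let $Y$ be $k$-robust and let $1\le t\le ck/\log n$ be an integer. Then $Y$ can be partitioned into $t$ sets, each $(ck/t)$-robust.*

Taking $Y=V$ and $t=\Theta(k/\log n)$ solves the problem of [1], with vertex-disjoint subgraphs. It also gives $\Omega(k/\log n)$ disjoint CDSs, matching the upper bound of [2]. By that upper bound, the range of $t$ is optimal up to the constant.

Both theorems rest on a sampling theorem. Keeping each vertex with probability $p$ may reduce the connectivity from $k$ to $\Theta(kp^2)$ [3]. We show that the dependence on $p$ becomes linear when vertices are sampled in suitable groups.

**Theorem 3.** *Every $k$-robust set $Y$ can be partitioned into connected sets, called atoms, with the following property. For every $p\in[0,1]$, if each atom is kept independently with probability $p$, then the union of the kept atoms fails to be a CDS with probability at most $ne^{-c_1pk}$.*

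These are existence theorems; we claim no running times. Theorem 1 does not settle the Zehavi–Itai conjecture.

### Outline

Section 3 proves Theorems 3 and 2. The proof of Theorem 1 then has three steps.

1. For arbitrary vertex costs, we find a random connected set that uses an $O(\log\log n/k)$ fraction of the total cost. It fails to dominate each given vertex with probability only $1/\operatorname{polylog} n$ (Section 4).
2. Using Theorem 3 and a potential function, we find $\Omega(k/\log\log n)$ *disjoint* such sets (Section 5).
3. We extend these sets to independent spanning trees (Section 6).

Extending disjoint, non-dominating trees is also the strategy used for random graphs in [8, 9].

## 2. Preliminaries

For a finite set $X$, let $X_p$ be a random subset containing each element independently with probability $p$. Every superset of a CDS is a CDS. Besides Menger's theorem and Chernoff bounds, we use three published results.

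**Fact A** ([3]). *If $Y$ is $\kappa$-robust in a graph with at most $n$ vertices and $\kappa p^2\ge C_0\log n$, then $Y_p$ is $c_0\kappa p^2$-robust with probability at least $1-n^{-4}$.*

The theorem of [3] says that the sampled subgraph is $\Omega(\kappa p^2)$-connected with probability $1-e^{-\Omega(\kappa p^2)}$. The domination part of Fact A follows from a Chernoff bound.

**Fact B** (Mader [10]). *A graph of average degree at least $4\ell$ has an $\ell$-connected subgraph.*

In a graph with designated terminals, paths are *element-disjoint* if they share no edge and no non-terminal vertex.

**Fact C** (Hind and Oellermann [11]; see also [12]). *Suppose every two terminals are joined by $\ell$ element-disjoint paths. For any edge between two non-terminals, either deleting it or contracting it preserves this property.*

Let $\mathcal U$ be a family of subsets of $X$ that is closed under taking supersets. The *depth* of $W\subseteq X$ is
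$$d(W)=\min\{|F|:W\setminus F\notin\mathcal U\}.$$

**Lemma 4.** *For $j>0$:*

*(a) if $p\le1/2$, then $\Pr[d(X_{2p})<j]\le 2^j\Pr[X_p\notin\mathcal U]$;*

*(b) if $p<1/2$, then $\Pr[d(X_p)\ge j]\cdot\Pr[X_{2p}\notin\mathcal U]\le2^{-j}$.*

*Proof.* (a) Obtain $X_p$ by keeping each element of $X_{2p}$ with probability $1/2$. A set $F$ witnessing $d(X_{2p})<j$ is entirely discarded with probability at least $2^{-j}$.

(b) We may assume $\emptyset\notin\mathcal U$. By Markov's inequality, it suffices to show that
$$\mathbb E\,2^{d(X_p)}\cdot\Pr[X_{2p}\notin\mathcal U]\le1.$$
We use induction on $|X|$, in the style of Talagrand [13]. The case $X=\emptyset$ is trivial.

Fix $z\in X$ and let $X'=X\setminus\{z\}$. Put
$$\beta_0=\Pr[X'_{2p}\notin\mathcal U],\qquad \beta_1=\Pr[X'_{2p}\cup\{z\}\notin\mathcal U],\qquad x=\beta_1/\beta_0\in[0,1].$$
If $z$ is sampled, we may either leave it out of $F$ or put it in $F$. Hence, by induction,
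$$\mathbb E\,2^{d(X_p)}\le\frac{1-p+p\min\{1/x,2\}}{\beta_0}\le\frac{1+2p(1-x)}{\beta_0}.$$
Also $\Pr[X_{2p}\notin\mathcal U]=\beta_0(1-2p(1-x))$. The product is at most $1$. ∎

## 3. Atoms and the decomposition theorem

### Proof of Theorem 3

Choose a large constant $C_1$ and then a much larger constant $C_2$. Put
$$q=\frac{C_1\log n}{k},\qquad p_0=\frac{C_2\log n}{k},\qquad j=\lceil12\log_2n\rceil,\qquad c_1=1/C_2.$$
If $p_0>1$, the claimed bound is trivial. So assume $p_0\le1$. Then $q\le 1/4$, and $n\ge k\ge C_2\log n$ is large.

It suffices to find atoms whose failure probability at rate $p_0$ is at most $1/n$. Indeed, a sample at rate $p$ can be coupled to contain $\lfloor p/p_0\rfloor$ independent samples at rate $p_0$, and $n^{-\lfloor p/p_0\rfloor}\le ne^{-c_1pk}$.

Say that $W$ *joins* $u$ and $v$ if some $u$–$v$ path has all its interior vertices in $W$. Call $u,v\in Y$ *linked* if $Y_{2q}$ joins them with probability at least $1-n^{-8}$. A *block* is a set of at least $k/C_1$ pairwise linked vertices of $Y$.

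**Step 1: every nonempty $U\subseteq Y$ inducing minimum degree at least $k/2$ contains a block.**

Let $W=U_{2q}$, and split $W$ uniformly at random into $W_1$ and $W_2$. For each maximal set $K\subseteq W_1$ inducing a $j$-connected graph, define
$$Q(K)=\{v\in U: v\text{ has at least }j\text{ neighbours in }K\}.$$

There are at most $n$ such sets $K$. In fact, by induction, a graph on $h$ vertices has at most $\max\{h-j,0\}$ of them. If $h>j$ and the graph is not $j$-connected, it is the union of two proper induced subgraphs sharing fewer than $j$ vertices, and each $j$-connected set lies in one of the two.

Each of the following three events has probability $1-O(1/n)$.

*(i) Some $K$ satisfies $|Q(K)\cap W_2|\ge j$.* By a Chernoff bound, every vertex of $U$ has at least $qk/2$ neighbours in $W$. Fact B then gives a $\lfloor qk/8\rfloor$-connected subgraph $H$ of $G[W]$, which we choose before splitting $W$. By Fact A, both $V(H)\cap W_1$ and $V(H)\cap W_2$ are $(j+1)$-robust in $H$. Take $K\supseteq V(H)\cap W_1$. Then $Q(K)\supseteq V(H)\cap W_2$.

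*(ii) Every $K$ with $|Q(K)|\le j/(12q)$ satisfies $|Q(K)\cap W_2|<j$.* Given $W_1$, the other vertices of $U$ enter $W_2$ independently with probability at most $2q$. So each such $K$ violates the claim with probability at most $(e/6)^j\le2^{-j}$.

*(iii) For every $K$, the vertices of $Q(K)$ are pairwise linked.* If $u,v\in Q(K)$, then $W_1$ joins them even after any $j-1$ of its vertices are deleted. Now $W_1$ is distributed as $Y_q\cap U$. For an unlinked pair, Lemma 4(b) therefore bounds the probability of this event by $n^82^{-j}\le n^{-4}$.

Some outcome satisfies all three events. The set $Q(K)$ from (i) is then a block, since $j/(12q)\ge k/C_1$.

**Step 2: constructing the atoms.**

Let $\Pi$ be the union of all blocks. It is nonempty by Step 1 with $U=Y$. Write $\Pi=Q_1\cup\dots\cup Q_m$ with blocks $Q_i$ and $2\le m\le n$, repeating a block if necessary.

By Step 1, every nonempty $U\subseteq Y\setminus\Pi$ has a vertex with fewer than $k/2$ neighbours in $U$. Removing such vertices one at a time orders $Y\setminus\Pi$. In this order, each $v$ has at least $k/3$ neighbours that lie in $\Pi$ or precede $v$. Call this set of neighbours $\Gamma(v)$. For every other $v\in V$, let $\Gamma(v)$ be the set of all its neighbours in $Y$.

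Split $Y$ uniformly at random into $A$ and $B$, and put $k'=\lfloor\min\{c_0,1/C_1\}k/4\rfloor$. With positive probability, all of the following hold.

- $B$ is $k'$-robust, and $|Q_i\cap B|\ge k'$ for all $i$.
- $|\Gamma(v)\cap A|\ge k/8$ for all $v\in V$.
- For each linked pair, given $A$, the set $A_{4q}$ fails to join the pair with probability at most $n^{-5}$.

The first two properties follow from Fact A and Chernoff bounds. For the third, $A_{4q}$ is unconditionally distributed as $Y_{2q}$, so by Markov's inequality each pair violates it with probability at most $n^{-3}$. Fix such $A$ and $B$.

Add terminals $x_1,\dots,x_m$ to $G[B]$, joining $x_i$ to all of $Q_i\cap B$. Fewer than $k'$ vertices of $B$ cannot separate two terminals. By Menger's theorem, any two terminals are joined by $k'$ element-disjoint paths.

Apply Fact C until no edge joins two non-terminals. The remaining non-terminals correspond to a partition of $B$ into connected sets. **The atoms are these sets, together with the single vertices of $A$.**

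Regard each atom $X\subseteq B$ as the hyperedge $\{i:X\cap Q_i\ne\emptyset\}$ on $[m]$. The reduced graph is bipartite between terminals and atoms, and any two terminals are still joined by $k'$ element-disjoint paths. So every cut of this hypergraph is crossed by at least $k'$ hyperedges.

**Step 3: sampling the atoms.**

We first show that the sampled hyperedges connect $[m]$; compare [14]. Let the hyperedges arrive at independent exponential times of rate $1$.

Suppose the current hypergraph has $\nu\ge2$ components. A hyperedge meeting $h\ge2$ components reduces $\nu$ by $h-1\ge h/2$ when it arrives. At least $k'$ hyperedges leave each component. Hence $\nu$ decreases at expected rate at least $k'\nu/2$, and $\mathbb E[\nu-1]\le me^{-k'\tau/2}$ at time $\tau$. By time $p_0$, each hyperedge has arrived with probability at most $p_0$.

Now sample all atoms at rate $p_0\ge4q$, and let $Z$ be their union. Except with probability
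$$ne^{-k'p_0/2}+n^{-3}+ne^{-p_0k/8}\le 1/n,$$
the sampled hyperedges connect $[m]$, the set $Z$ joins every linked pair, and $Z$ meets every $\Gamma(v)$.

In that case, each $Z\cap Q_i$ lies in a single component of $G[Z]$. The sampled atoms in $B$ make this the same component for all $i$. By induction along the order, this component also contains $Z\setminus\Pi$. Finally, $Z$ dominates $G$ because it meets every $\Gamma(v)$. ∎

### Proof of Theorem 2

Let $c=c_1/12$, and colour the atoms independently and uniformly with $t$ colours. Apply Lemma 4(a) to the family of sets of atoms whose union is a CDS. A given colour class has depth less than $ck/t$ with probability at most
$$2^{ck/t}\cdot ne^{-c_1k/(2t)}\le ne^{-5ck/t}\le n^{-4}.$$
So in some colouring all classes have depth at least $ck/t$. Deleting fewer than $ck/t$ vertices damages fewer than $ck/t$ atoms. Hence the union of each class is $(ck/t)$-robust. ∎

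## 4. One cheap, almost dominating, connected set

For vertex costs $a$, write $a(S)=\sum_{u\in S}a(u)$.

**Lemma 5.** *Let $Y$ be $\kappa$-robust in a graph $H$, with $|Y|\le n$. Let $a:Y\to\mathbb R_{\ge0}$ and $1\le g\le\kappa$. There is a random nonempty connected set $S\subseteq Y$ such that*
$$\mathbb E\,a(S)\le\frac{250\,g\,a(Y)}{\kappa},\qquad \Pr[v\notin N[S]]\le6e^{-g/2}\log n\quad\text{for every }v\in V(H).$$

We adapt the moat-growing method of [15, 16]. Moats grow from randomly chosen sources. A moat stops once it sees many vertices that are expensive compared with the current time, because one of them is then likely to be a source.

*Proof.* If $a(Y)=0$, take $S=Y$. Otherwise add $a(Y)/|Y|$ to every cost. From now on $a$ denotes the new costs. Their total $\Lambda$ is twice the original total, and any two of them have ratio at most $n+1$.

Let $\rho$ be a cheapest vertex, so $a(\rho)\le\Lambda/\kappa$. Call the vertices of $\Sigma=Y_{g/\kappa}$ *sources*. All ties below are broken by a fixed order.

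**The process.** We work in $H[Y]$, in continuous time $\tau\ge0$. We maintain a forest $F$ on $Y$, initially without edges, whose components are called *clusters*.

At time $a(s)$, a token is placed on the source $s$. A cluster is *active* while it holds a token. Let $y(u)$ be the total time for which the cluster containing $u$ has been active so far. The *core* of a cluster $M$ is
$$I(M)=\{u\in M:y(u)\ge a(u)\}.$$
At each time $\tau$, after placing tokens, apply the following rules in order.

- **Merge.** While an edge $uv$ between different clusters satisfies $y(u)+y(v)=a(u)+a(v)$, add it to $F$.
- **Stop.** Remove all tokens from an active cluster $M$ if either (1) $\rho\in N[I(M)]$, or (2) $N[I(M)]$ contains at least $\kappa/2$ vertices of cost greater than $2\tau$.

The process ends, since a cluster that stayed active forever would eventually have $\rho$ in its core.

The sources whose tokens are removed together from one cluster form a *team*. In case (1), the team's *target* is $\rho$. Otherwise, its target is the cheapest source among the vertices counted in (2), if there is one. For a team with a target, choose an *anchor*: a vertex of the core $I(M)$, taken at the stopping time, that is equal or adjacent to the target. Targets and anchors do not affect the process.

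For each team, take the smallest subtree of $F$ containing the team and its anchor, if it has one. Let $F'$ be the union of these subtrees. Let $S$ be the component containing $\rho$ of $H[\Sigma\cup\{\rho\}\cup V(F')]$. If a team's target lies in $S$, then so does the team.

**Domination.** The process up to time $\tau$ depends only on which vertices of cost at most $\tau$ are sources. We reveal this information as time passes.

Fix $v\in V(H)$. With probability at least $1-e^{-g}$, the set $N_H[v]$ contains a source. Let $s_0$ be the cheapest one.

Suppose $s_i$ has been defined. It is identified by time $a(s_i)$, and its team stops at a time $\tau_i\ge a(s_i)$. If case (1) applies, then $s_i,\dots,s_0\in S$, and so $v\in N[S]$.

Otherwise, the vertices counted in (2) are all still unrevealed at time $\tau_i$. With conditional probability at least $1-e^{-g/2}$, one of them is a source. The team then has a target $s_{i+1}$, and $a(s_{i+1})>2a(s_i)$.

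Since the costs double, this sequence has at most $\log_2(n+1)+1$ terms. Therefore
$$\Pr[v\notin N[S]]\le(\log_2(n+1)+2)e^{-g/2}\le6e^{-g/2}\log n.$$

**Cost.** Let $\nu(\tau)$ be the number of active clusters at time $\tau$, plus the number of tokens not yet placed. We prove that, for every outcome of $\Sigma$,
$$\sum_{uv\in E(F')}(a(u)+a(v))\le4\int_0^\infty\nu(\tau)\,d\tau, \tag{4.1}$$
$$\int_0^\infty\nu(\tau)\,d\tau\le10\,a(\Sigma)+20\Lambda/\kappa. \tag{4.2}$$
We may ignore the finitely many times at which a token is placed or a rule is applied.

*Proof of (4.1).* By the merge rule, the left side equals
$$\int_0^\infty\sum_{M\text{ active at }\tau}\deg(M)\,d\tau,$$
where $\deg(M)$ counts the edges of $F'$ leaving $M$.

Fix $\tau$ and contract the current clusters. The edges of $F'$ between clusters form a forest. Each of these edges lies in the subtree of a team that stops after $\tau$. So each leaf of this forest contains a member or the anchor of such a team.

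At most $\nu(\tau)$ clusters contain a member of such a team. There are also at most $\nu(\tau)$ such teams, and each has at most one anchor. So there are at most $2\nu(\tau)$ leaves.

In a forest, the sum of $\deg-2$ over any set of vertices is at most the number of leaves. Thus the active clusters have total degree at most $4\nu(\tau)$.

*Proof of (4.2).* Fix $\tau$. Consider the clusters that, at time $5\tau$, hold the token of a source $s$ with $a(s)\le\tau/2$. For each of them, choose one such $s$ and record the cluster containing $s$ at time $\tau$. Let $\mathcal R(\tau)$ be the set of recorded clusters. Then
$$\nu(5\tau)\le|\mathcal R(\tau)|+|\{s\in\Sigma:a(s)>\tau/2\}|. \tag{4.3}$$

Take $M\in\mathcal R(\tau)$, with chosen source $s$. At time $\tau$ we have $y(s)\ge\tau-a(s)\ge a(s)$, so $I(M)\ne\emptyset$. Since $M$ is active, neither stopping condition holds. Thus $N[I(M)]\setminus I(M)$ separates $I(M)$ from $\rho$ in $H[Y]$. This set has at least $\kappa$ vertices, and at least $\kappa/2$ of them have cost at most $2\tau$.

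Let $u$ be one of these cheap vertices, and let $w\in I(M)$ be a neighbour of $u$. At time $\tau$ we have $y(u)<a(u)$. If $u\in M$, this holds because $u\notin I(M)$. Otherwise, it follows from $y(u)+y(w)<a(u)+a(w)$ and $y(w)\ge a(w)$.

The cluster containing $w$ is active throughout $[\tau,5\tau]$. It therefore contains $u$ by time $\tau+a(u)$, and $y(u)$ reaches $a(u)$ by time $\tau+2a(u)\le5\tau$. Writing $\theta(u)$ for the first time at which $y(u)=a(u)$, we get
$$\theta(u)-2a(u)\le\tau<\theta(u).$$

Distinct members of $\mathcal R(\tau)$ lie in distinct clusters at time $5\tau$, so they give disjoint sets of vertices $u$. Each $u$ can occur only for $\tau$ in an interval of length $2a(u)$. Hence
$$\frac\kappa2\int_0^\infty|\mathcal R(\tau)|\,d\tau\le2\Lambda.$$
Integrating (4.3) now gives (4.2).

Together, (4.1) and (4.2) give $a(S)\le41a(\Sigma)+81\Lambda/\kappa$. Since $\mathbb E\,a(\Sigma)=g\Lambda/\kappa$, we obtain $\mathbb E\,a(S)\le122g\Lambda/\kappa$. This implies the stated bound for the original costs. ∎

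## 5. Packing almost dominating sets

**Theorem 6.** *Let $Y$ be $k$-robust in $G$, with $k\ge C\log^2n$. Let $1\le g\le\log n$ and $\eta=12e^{-g/2}\log n$. There is a random sequence of $t=\lfloor ck/g\rfloor$ pairwise disjoint nonempty connected sets $S_1,\dots,S_t\subseteq Y$ such that, for all $v\in V$ and $I\subseteq[t]$,*
$$\Pr[\,v\notin N[S_i]\text{ for all }i\in I\,]\le\eta^{|I|}.$$

We apply Lemma 5 repeatedly. The costs will measure the damage that removing a vertex does to the connectivity of what remains.

For a vertex set $Z$ in a graph $H$ with at least two vertices, define
$$f(Z)=\operatorname{comp}(Z)+|V(H)\setminus N[Z]|-1,$$
where $\operatorname{comp}(Z)$ is the number of components of $H[Z]$. Then $0\le f\le|V(H)|$, and $f(Z)=0$ exactly when $Z$ is a CDS. Adding a vertex to $Z$ never increases $f$.

**Lemma 7.** *For all $Z,\Delta\subseteq V(H)$, there are weights $w:\Delta\to\mathbb R_{\ge0}$ with $w(\Delta)\le6f(Z\setminus\Delta)$ such that*
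$$f(Z\setminus R)\le f(Z)+w(R)\qquad\text{for every }R\subseteq\Delta.$$

*Proof.* We first claim that if $Z'\subseteq Z$ and $f(Z')>f(Z)$, then adding at most two vertices of $Z$ to $Z'$ decreases $f$. This is the short-connector observation used in [1, 2].

If some vertex outside $N[Z']$ has a neighbour in $Z$, adding that neighbour works. Otherwise, each vertex outside $N[Z']$ is either outside $N[Z]$ or an isolated vertex of $H[Z]$. Since $f(Z')>f(Z)$, some component of $H[Z]$ then contains two components of $H[Z']$, and all its vertices lie in $N[Z']$. A shortest path within it between distinct components of $H[Z']$ has at most two interior vertices. Adding these proves the claim.

Put $Z_0=Z\setminus\Delta$. By the claim, there is $J\subseteq Z\cap\Delta$ with $|J|\le2f(Z_0)$ such that $Z_1=Z_0\cup J$ satisfies $f(Z_1)=f(Z)$. If $J=\emptyset$, take $w=0$.

Otherwise, build a forest $T$ on $V(H)$ as follows. Take a maximal spanning forest of $H[Z_0]$ and extend it to one of $H[Z_1]$. Attach each vertex of $N[Z_1]\setminus Z_1$ as a leaf to a neighbour in $Z_1$, using a neighbour in $Z_0$ when possible. Then $T$ has $f(Z)+1$ components. The number of its edges meeting $J$ is at most
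$$\bigl(\operatorname{comp}(Z_0)+|J|-1\bigr)+|V(H)\setminus N[Z_0]|=f(Z_0)+|J|\le3f(Z_0).$$
Set $w(u)=\deg_T(u)$ for $u\in J$, and $w=0$ elsewhere. Then $w(\Delta)\le6f(Z_0)$.

Given $R\subseteq\Delta$, delete all edges of $T$ meeting $R\cap J$. This leaves at most $f(Z)+1+w(R)$ components. Every remaining edge meets $Z_1\setminus R$, and all vertices outside $Z_1\setminus R$ have degree at most one. So there are at least $f(Z_1\setminus R)+1\ge f(Z\setminus R)+1$ components. ∎

### Proof of Theorem 6

Let $\mathcal A$ be the set of atoms of $Y$ from Theorem 3. Define a graph $H$ whose vertices are the atoms and a new vertex $v^*$ for each $v\in V$. Two atoms are adjacent if $G$ has an edge between them. The vertex $v^*$ is adjacent to the atoms meeting $N_G[v]$.

If the union of a set of atoms is a CDS of $G$, then that set is a CDS of $H$. With $f$ defined in $H$, we therefore have
$$\mathbb E f(\mathcal A_p)\le2n^2e^{-c_1pk}. \tag{5.1}$$

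Put $\lambda=\sqrt{c_1k/(4e)}$ and $\delta=1-e^{-1/\lambda}$. For large $C$, the number $\lambda$ is at least a large multiple of $\log n$, and $\delta\ge1/(2\lambda)$. For $\mathcal B\subseteq\mathcal A$, define the potential
$$\Phi(\mathcal B)=\int_0^\infty\lambda e^{-\lambda x}\;\mathbb E f\bigl(\mathcal B_{\delta e^{-x}/2}\bigr)\,dx.$$
Thus $\Phi(\mathcal B)=\mathbb E f(Z)$, where $Z$ is a sample of $\mathcal B$ at a random rate. The potential has three properties.

- **(P1)** $\Phi(\mathcal A)\le4n^2e^{-\lambda}\le e^{-3\lambda/4}$. For $x\le1$ the sampling rate is at least $1/(4e\lambda)$, and we use (5.1). For $x>1$ we use $f\le2n$.
- **(P2)** $\Pr[\mathcal B_{\delta/2}\text{ is not a CDS of }H]\le\Phi(\mathcal B)$. This follows from the monotonicity of $f$.
- **(P3)** $\mathbb E\,\Phi(\mathcal B\setminus\mathcal B_\delta)\le e\,\Phi(\mathcal B)$. Removing $\mathcal B_\delta$ replaces $x$ by $x+1/\lambda$ in the sampling rate.

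Start with $\mathcal B=\mathcal A$. While $\Phi(\mathcal B)\le e^{-\lambda/2}$, we can perform the following step.

**Choose a robust sample.** By Lemma 4(a) and (P2), the set $\mathcal B_\delta$ fails to be $(\lambda/4)$-robust in $H$ with probability at most $2^{\lambda/4}e^{-\lambda/2}<1/2$. By (P3) and Markov's inequality, $\Phi(\mathcal B\setminus\mathcal B_\delta)>6\Phi(\mathcal B)$ has probability less than $1/2$. So we can fix a $(\lambda/4)$-robust set $\Delta\subseteq\mathcal B$ with $\Phi(\mathcal B\setminus\Delta)\le6\Phi(\mathcal B)$.

**Define costs.** Apply Lemma 7 to $\Delta$ and the random set $Z$ defining $\Phi(\mathcal B)$, and average the weights over $Z$. This gives costs $a$ on $\Delta$ such that
$$a(\Delta)\le6\Phi(\mathcal B\setminus\Delta)\le36\Phi(\mathcal B)$$
and
$$\Phi(\mathcal B\setminus R)\le\Phi(\mathcal B)+a(R)\qquad\text{for all }R\subseteq\Delta.$$

**Remove a connected set.** Lemma 5, with $\kappa=\lambda/4\ge g$, gives a random connected set $S\subseteq\Delta$ with $\mathbb E\,a(S)\le36000\,g\,\Phi(\mathcal B)/\lambda$. Draw $S$ conditioned on $a(S)$ being at most twice this bound. The conditioning event has probability at least $1/2$, so $\Pr[v^*\notin N_H[S]]\le\eta$ for every $v$. Output the union of the atoms in $S$, and replace $\mathcal B$ by $\mathcal B\setminus S$.

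Each step multiplies $\Phi$ by at most $\exp(72000g/\lambda)$. By (P1), we can perform $\lfloor\lambda^2/(288000g)\rfloor=\lfloor ck/g\rfloor$ steps.

The output sets are disjoint and connected in $G$. Conditioned on all earlier steps, each output set fails to dominate a given vertex with probability at most $\eta$. The product bound follows. ∎

## 6. Independent spanning trees

The next lemma repairs failures of domination. The number of auxiliary sets it needs depends on the number of failures at a single vertex, not on the number of trees.

**Lemma 8.** *Let $S_1,\dots,S_\gamma,Y_1,\dots,Y_s$ be pairwise disjoint subsets of $V\setminus\{r\}$ such that:*

- *each $S_i$ is connected and contains a neighbour of $r$;*
- *each list $L(v)=\{i:v\notin N[S_i]\}$ has size at most $s$;*
- *each $Y_h$ is $(C_0s^2\log n)$-robust.*

*Then $G$ has $\gamma$ independent spanning trees rooted at $r$. In these trees, all children of $r$ and all interior vertices of paths to $r$ lie in $\bigcup_iS_i\cup\bigcup_hY_h$.*

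*Proof.* Each $u\in\bigcup_hY_h$ with $L(u)\ne\emptyset$ independently chooses a uniformly random $\chi(u)\in L(u)$. Put
$$Z_{h,i}=\{u\in Y_h:i\notin L(u)\text{ or }\chi(u)=i\}.$$
For fixed $h$ and $i$, the vertices of $Y_h$ belong to $Z_{h,i}$ independently, each with probability at least $1/s$. By Fact A and a union bound over at most $n^2$ pairs, we can fix $\chi$ so that every $Z_{h,i}$ is a CDS. In particular, $Z_{h,i}$ meets $N[S_i]$.

For each $v$, choose an injection $h_v:L(v)\to[s]$. If $v\in Y_h$ and $L(v)\ne\emptyset$, require that $h_v(\chi(v))=h$.

Define the parent of $v\ne r$ in the tree $T_i$ as follows.

1. If $v\in S_i$, use a fixed spanning tree of $G[S_i\cup\{r\}]$ rooted at $r$.
2. If $v\in N[S_i]\setminus S_i$, use a neighbour in $S_i$.
3. If $i\in L(v)$, let $h=h_v(i)$. If $v\notin Z_{h,i}$, use a neighbour in $Z_{h,i}$. If $v\in Z_{h,i}$, use the next vertex on a shortest path in $G[Z_{h,i}]$ from $v$ to $Z_{h,i}\cap N[S_i]$.

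Every $u\in Z_{h,i}$ with $i\in L(u)$ has $\chi(u)=i$, and hence $h_u(i)=h$. So a sequence of parents that enters $Z_{h,i}$ stays there, getting closer to $N[S_i]$ at each step until it reaches $N[S_i]$. It then passes through $S_i$ to $r$. Thus $T_i$ is a spanning tree, and the children of $r$ in $T_i$ lie in $S_i$.

If $i\notin L(v)$, the interior of the $v$–$r$ path in $T_i$ lies in $S_i$. Otherwise it lies in $S_i\cup Y_{h_v(i)}$. Since $h_v$ is injective, these interiors are pairwise disjoint. ∎

### Proof of Theorem 1

Since $n>k\ge C\log^4n$, taking $C$ large makes $n$ as large as we need. By Fact A, partition $V$ into two $(c_0k/4)$-robust sets $Y$ and $Y'$. Put
$$s=\lceil3\log n\rceil,\qquad g=20\log\log n.$$

By Theorem 2, partition $Y'$ into $bs$ sets, each $(C_0s^2\log n)$-robust, where $b=\Theta(k/\log^4n)$ and $b\ge2$.

Apply Theorem 6 to $Y$. It gives $t=\Theta(k/g)$ disjoint connected sets, with $\eta=12(\log n)^{-9}$.

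Form $b$ groups by index. Each group receives $s$ of the robust sets and $\gamma=\lfloor t/b\rfloor$ of the connected sets. We have $\gamma=\Theta(\log^4n/g)$, with implied constants independent of $C$. So for large $n$, both $\gamma\ge2s$ and $\gamma\eta\le1/e$.

Fix a vertex and a group. The probability that at least $s$ of the group's connected sets fail to dominate the vertex is at most
$$\binom\gamma s\eta^s\le e^{-s}\le n^{-3}.$$
By a union bound, we can fix an outcome in which this happens for no vertex and no group.

At most one group has a set containing $r$; discard that group. In every other group, discard the connected sets that do not dominate $r$, of which there are fewer than $s$. Then apply Lemma 8 to each remaining group.

Different groups use disjoint sets of vertices, so all the resulting trees are independent. Their number is at least
$$(b-1)(\gamma-s)\ge b\gamma/4=\Omega(k/\log\log n).\qquad∎$$

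## 7. What remains open

Theorem 2 determines, up to constants, how far vertex connectivity can be split among disjoint dominating subgraphs. For independent spanning trees, two gaps remain.

The first is the factor $\log\log n$. The second is the range of $k$. For $C\log n\le k<C\log^4n$ we obtain only the $\Omega(k/\log n)$ trees that follow from Theorem 2, and for smaller $k$ we obtain nothing new. In particular, we do not prove a bound that depends on $k$ alone and tends to infinity.
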